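\documentclass[12pt, leqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mytheorem}{Theorem}
\renewcommand{\themytheorem}{\Alph{mytheorem}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\ze}{\zeta}
\newcommand{\mean}{\operatorname{mean}}

\begin{document}

\title{On the size of the Fatou set of a $p$-harmonic function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to an absolute constant factor, the loss of dimension in Fatou's theorem for $p$-harmonic functions in a bounded $C^1$ domain of $\R^n$, for all $n\ge2$ and $1<p\le\infty$. Let $\be(p)=(p-1)(p-2)^2/(p^2+(p-2)^2)$. We first show that every positive $p$-harmonic function has finite nontangential variation, and hence a nontangential limit, on a set of Hausdorff dimension at least $\max\{n-1-\be(p),c_0n\}$. This extends Bourgain's theorem on radial variation to the $p$-Laplacian. For $p\neq2$ we then construct a bounded $p$-harmonic function whose radial limits exist only on a set of dimension at most $n-1-c_1\min\{n,\be(p)\}$. Here $c_0,c_1>0$ are absolute constants. In particular, Fatou's theorem fails for $\infty$-harmonic functions.
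\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec1}

Let $n\ge2$. We write points of $\R^n$ as $z=(x,y)$ with $x\in\R^{n-1}$, and put $\R^n_+=\{y>0\}$ and $e_n=(0,1)$. For $1<p<\infty$ a function is $p$-harmonic if it is a continuous weak solution of
\begin{equation}\label{1.1}
\nabla\cdot(|\nabla u|^{p-2}\nabla u)=0 .
\end{equation}
It is $\infty$-harmonic if it is a viscosity solution of $\langle D^2u\,\nabla u,\nabla u\rangle=0$. If $u$ is defined in a $C^1$ domain $\Om$, its \emph{Fatou set} $\mathcal F(u)$ consists of the $\xi\in\partial\Om$ at which $u$ has a finite limit along the inner normal. For bounded harmonic $u$ this set has full measure. Wolff, for $p>2$, and Lewis, for $p<2$, found that the nonlinear case is different.

\begin{theorem}[\cite{W,L}]\label{thm1.1}
Let $1<p<\infty$, $p\ne2$. There is a bounded $p$-harmonic function in $\R^2_+$ whose Fatou set has length zero.
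\end{theorem}

Their proof rests on the following failure of the mean value property.

\begin{theorem}[\cite{W,L}]\label{thm1.2}
Let $1<p<\infty$, $p\neq 2$. There is a bounded Lipschitz function $\Phi_0$ on $\overline{\R^2_+}$, $p$-harmonic in $\R^2_+$ and of period one in $x$, which tends to $0$ uniformly as $y\to\infty$ and satisfies $\int_0^1\Phi_0(x,0)\,dx\ne0$.
\end{theorem}

Wolff asked how much of Fatou's theorem survives. Manfredi and Weitsman \cite{MW} and Fabes, Garofalo, Mar\'in-Malave, and Salsa \cite{FGMS} proved that $\dim\mathcal F(u)\ge a(n,p)>0$ for bounded $u$ and $p<\infty$, where $\dim$ is Hausdorff dimension. This bound is not explicit, and Varpanen \cite[section 8]{V} records that no estimate for it was known even when $n=2$. Akman, Lewis, and Vogel carried Theorem \ref{thm1.1} over to the disk \cite{ALV1} and to complements of planes \cite{ALV2}. In \cite[section 6]{ALV1} they asked whether it holds in the ball of $\R^n$, and whether a Fatou set can have smaller dimension than the boundary.

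For harmonic functions there is a statement stronger than the existence of limits. Bourgain \cite{B} proved that a positive harmonic function in the disk has finite variation along a set of radii of dimension one. His theorem has been extended to smooth and to Lipschitz domains in $\R^n$ \cite{MH,MR,FMR}, and to variation over cones \cite{F}. These proofs use the linearity of the equation. For $p$-harmonic functions on regular trees, the least dimension of the Fatou set and of the set of finite variation was found by Kaufman and Wu \cite{KW}; see also \cite{CFPR}.

Our first theorem is a version of Bourgain's theorem for every $p$, with an explicit bound on the dimension. Let $d(z)$ be the distance from $z$ to $\partial\Om$, and let $\mathcal B(u)$ be the set of $\xi\in\partial\Om$ such that
\begin{equation}\label{1.2}
\int_{\{z\in\Om:\ |z-\xi|<\alpha d(z)\}}|\nabla u|\,d^{\,1-n}\,dz<\infty\quad\text{for every }\alpha>1 .
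\end{equation}
At such a point $u$ has finite variation along the normal and a nontangential limit, by Lemma \ref{lem2.1}$(c)$. Thus $\mathcal B(u)\subset\mathcal F(u)$. Put
\begin{equation}\label{1.3}
\be(p)=\frac{(p-1)(p-2)^2}{p^2+(p-2)^2}\quad\text{for }1<p<\infty,\qquad \be(\infty)=\infty .
\end{equation}

\begin{mytheorem}\label{thmA}
There is an absolute constant $c_0>0$ with the following property. Let $\Om\subset\R^n$ be a bounded $C^1$ domain, $1<p\le\infty$, and let $u>0$ be $p$-harmonic in $\Om$. Then for every ball $B$ centered on $\partial\Om$,
\[
\dim(\mathcal B(u)\cap B)\ \ge\ \max\{\,n-1-\be(p),\ c_0n\,\}.
\]
\end{mytheorem}

Our second theorem shows that this loss of dimension occurs, up to a constant factor, even if one asks only for limits.

\begin{mytheorem}\label{thmB}
There is an absolute constant $c_1>0$ with the following property. Let $\Om\subset\R^n$ be a bounded $C^1$ domain and $1<p\le\infty$, $p\ne2$. Then there are a bounded $p$-harmonic function $u$ in $\Om$ and a set $E\subset\partial\Om$ with
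\[
\dim E\ \le\ n-1-c_1\min\{n,\be(p)\}
\]
such that $u$ has no limit along any nontangential curve ending in $\partial\Om\setminus E$.
\end{mytheorem}

Theorem \ref{thmB} answers both questions from \cite{ALV1} mentioned above. The two theorems together give the following.

\begin{mytheorem}\label{thmC}
Let $\Om\subset\R^n$ be a bounded $C^1$ domain and $1<p\le\infty$. Let $\tau(\Om,p)$ be the infimum of $\dim\mathcal F(u)$ over all bounded $p$-harmonic $u$ in $\Om$. Then $\tau(\Om,p)\ge c_0n$ and
\[
c_1\min\{n,\be(p)\}\ \le\ n-1-\tau(\Om,p)\ \le\ \min\{n,\be(p)\}.
\]
The same is true with $\mathcal B(u)$ in place of $\mathcal F(u)$.
\end{mytheorem}

So the loss is of order $(p-2)^2$ near $p=2$, of order $p-1$ near $p=1$, and of order $\min\{n,p\}$ for large $p$. For fixed finite $p$ it stays bounded as $n\to\infty$. We do not find its exact value.

The number $\be(p)$ comes from a Hardy inequality with weight $e^w$, which holds for every $p$-harmonic $w$ in $\R^n_+$ and limits how fast the horizontal means of $e^w$ can decay. To pass from this to Theorem \ref{thmA}, we minimize the sum of $u$ and a penalty that records the variation of $u$. A blow-up argument shows that the infimum is approached only at the boundary. For Theorem \ref{thmB} we use gap series, as Wolff did, and a multiplicative barrier in the spirit of Llorente, Manfredi, and Wu \cite{LMW}. Our series are strict subsolutions rather than solutions. This allows the ratio of consecutive frequencies to stay fixed, and to be estimated in terms of $p$.

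Section \ref{sec2} collects basic facts and barriers. Theorems \ref{thmA} and \ref{thmB} are proved in sections \ref{sec3} and \ref{sec4}, which are independent of each other. Section \ref{sec5} contains some remarks and questions.

\section{Basic estimates and definitions}\label{sec2}

A constant is \emph{absolute} if it depends on none of $n,p,\Om$. The letters $c,C$ denote positive constants which may change from line to line. For a symmetric matrix $X$, $|X|$ is the operator norm. If $g\ne0$, put
\[
F(g,X)=\frac1p\operatorname{tr}X+\frac{p-2}{p}\,\frac{\langle Xg,g\rangle}{|g|^2},
\]
with the limiting meaning when $p=\infty$, and write $F[\phi]=F(\nabla\phi,D^2\phi)$. We say that $\phi$ \emph{touches $v$ from below} at $z$ if $\phi\le v$ near $z$ with equality at $z$.

\begin{lemma}\label{lem2.1}
Let $1<p\le\infty$. The comparison principle holds for $p$-harmonic functions in bounded open sets, and locally uniform limits of $p$-harmonic functions are $p$-harmonic. If $v$ is $p$-harmonic in $2B$, where $B$ is a ball of radius $r$, then with $C=C(n,p)$:
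\begin{itemize}
\item[$(a)$] $\sup_Bv\le C\inf_Bv$ if $v\ge0$;
\item[$(b)$] $\sup_B|\nabla v|\le Cr^{-1}\sup_{2B}|v|$;
\item[$(c)$] $\sup_B|\nabla v|\le Cr^{-n}\int_{2B}|\nabla v|$;
\item[$(d)$] if $p<\infty$, then $\sup_Be^v\le Cr^{-n}\int_{2B}e^v$, $v$ is $C^1$, and $v$ is smooth where $\nabla v\neq0$.
\end{itemize}
If $\Om$ is a bounded $C^1$ domain, each $f\in C(\partial\Om)$ has a $p$-harmonic extension $\hat f\in C(\bar\Om)$. There are $C,\alpha>0$ depending on $\Om,p$ such that for $\xi\in\partial\Om$, $z\in\Om$, and small $r$,
\begin{equation}\label{2.1}
|\hat f(z)-f(\xi)|\le \operatorname*{osc}_{\partial\Om\cap B(\xi,r)}f+C(|z-\xi|/r)^\alpha\max|f| .
\end{equation}
\end{lemma}

\begin{proof}
See \cite[chapters 3 and 6]{HKM} and \cite{T} for $p<\infty$, noting that $e^v$ is a subsolution, and \cite{ACJ} for $p=\infty$. For $(c)$, observe that $(b)$ and the usual interpolation argument bound $\sup|v-a|$ by the mean of $|v-a|$ over a larger ball, for any constant $a$. Then apply Poincar\'e's inequality.
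\end{proof}

\begin{lemma}\label{lem2.2}
If $\phi\in C^2$ touches a $p$-harmonic function $v$ from below at $z$, then $F(g,D^2\phi(z))\le0$ for some $g\neq0$ arbitrarily close to $\nabla\phi(z)$.
\end{lemma}

\begin{proof}
If $\nabla\phi(z)\ne0$ we may take $g=\nabla\phi(z)$, since $v$ is a viscosity solution \cite{JLM}. Suppose $\nabla\phi(z)=0$ and the lemma fails. For small $\de>0$ the matrix $X=D^2\phi(z)-\de I$ is invertible, and $F(g,X)>0$ for all $g\ne0$. Let $\phi_a(\ze)=\frac12\langle X(\ze-a),\ze-a\rangle$. Then $v-\phi_z$ has a strict minimum at $z$ over a small closed ball. For $a$ near $z$, the minimum of $v-\phi_a$ over this ball is therefore attained in its interior. By the first case it is attained at $a$. Hence $v(\ze)-v(a)\ge-C|\ze-a|^2$ for all $a,\ze$ near $z$, so $v$ is constant near $z$. This gives $X\le0$, a contradiction.
\end{proof}

In particular, a smooth $\phi$ with $\nabla\phi\ne0$ and $F[\phi]>0$ can be used as a lower barrier. Our main barriers are powers of
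\[
q(z)=y/|z|^2,\qquad z\in\R^n_+ .
\]
We have $|\nabla q|=|z|^{-2}$, $q\le|z|^{-1}$, and $|D^2q|\le14|z|^{-3}$. Therefore
\begin{equation}\label{2.2}
F[q^K]\ge\frac{Kq^{K-1}}{|z|^{3}}\cdot\frac{(K-1)(p-1)-14(n+p)}{p}\ge \frac{Kq^{K-1}}{|z|^{3}}\quad\text{if }K\ge1+15\,\frac{n+p}{p-1}.
\end{equation}

\begin{lemma}\label{lem2.3}
Let $n\le p\le\infty$ and $0<\rho\le1$. There is $\omega(\rho)\in(0,1)$, depending only on $\rho$, with the following property. Let $U\ge0$ be continuous in $\{|x-x_1|\le3h,\ t\le y\le t+3h\}$ and $p$-harmonic in its interior. If $U(x,t)\ge1$ for $|x-x_1|\le\rho h$, then $U(x,t+h)\ge\omega(\rho)$ for $|x-x_1|\le h$.
\end{lemma}

\begin{proof}
Assume $x_1=0$, $t=0$, $h=1$. Since $p\ge n$, we can take $K=61$ in \eqref{2.2}. Let $a=\rho^2/3$ and $q_a=q(x,y+a)$. The region $\{y>0,\ q_a>1/3\}$ lies in the cylinder. On the flat part of its boundary, $|x|\le\rho$ and $q_a\le1/a$. Hence $U\ge a^K(q_a^K-3^{-K})$ in this region. Finally, $q_a(x,1)\ge12/25$ for $|x|\le1$.
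\end{proof}

\begin{lemma}\label{lem2.4}
Let $v$ be $p$-harmonic in $\Om$, a half-space or a bounded $C^1$ domain. The points $\xi$ with $\liminf_{z\to\xi}v(z)<\infty$ are dense in $\partial\Om$.
\end{lemma}

\begin{proof}
Suppose $\xi\in\partial\Om$ and $v\to\infty$ at every point of $\partial\Om\cap B(\xi,3r)$. Choose $z_1\in B(\xi,r)\setminus\bar\Om$. Then $v$ has a finite lower bound $m$ in the nonempty set $\Om\cap B(z_1,r)$. Let $\psi$ be a strictly decreasing function of $|z-z_1|$ which is $p$-harmonic for $z\neq z_1$ and vanishes on $\partial B(z_1,r)$. By comparison, $v-m\ge M\psi$ in $\Om\cap B(z_1,r)$ for every $M$. This is impossible.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{sec3}

\subsection{A Hardy inequality}

\begin{lemma}\label{lem3.1}
Let $1<p<\infty$, $\be>\be(p)$, and $a=p-1-\be$. There are $\kappa,c>0$, which can be taken locally constant in $\be$, such that
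\begin{equation}\label{3.1}
\be-g_n+\kappa\left(|g|^p+a|g|^{p-2}g_n\right)\ge c\,(1+|g|^p)\quad\text{for all }g\in\R^n .
\end{equation}
\end{lemma}

\begin{proof}
The left side is continuous in $g$ and asymptotic to $\kappa|g|^p$ at infinity. It therefore suffices to find $\kappa>0$ with
\begin{equation}\label{3.2}
|R-\kappa aR^{p-1}|<\be+\kappa R^p\quad\text{for all }R\ge0 .
\end{equation}
Then \eqref{3.1} holds, and it persists for nearby $\be$ with the same $\kappa$ and with $c/2$.

Suppose $a>0$, and let $b=|p-2|/p<1$. The condition $\be>\be(p)$ means that $\be>ab^2$. If $p=2$, take $\kappa=1/a$. Otherwise take $\kappa=a^{1-p}b^{2-p}$ and write $R=abt$. The inequality $|\sinh b\theta|\le b|\sinh\theta|$ with $\theta=\frac p2\log t$ reads $|t-t^{p-1}|\le b|1-t^p|$. Hence
\[
|R-\kappa aR^{p-1}|=ab\,|t-t^{p-1}|\le ab^2(1+t^p)<\be+\kappa R^p .
\]
If $a\le0$, then $|a|<\be$. In this case take $\kappa=\be^{1-p}$ and use $(R-\be)(\kappa R^{p-1}-1)\ge0$.
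\end{proof}

\begin{lemma}\label{lem3.2}
Let $1<p<\infty$ and $\be>\be(p)$. If $w$ is $p$-harmonic in $\R^n_+$ and $\phi\ge0$ is Lipschitz with compact support in $\R^n_+$, then
\begin{equation}\label{3.3}
\int\phi^p\,e^wy^{-\be-1}\,dz\le C\int|y\nabla\phi|^p\,e^wy^{-\be-1}\,dz .
\end{equation}
Here $C=C(p,\be)$ is locally bounded in $\be$.
\end{lemma}

\begin{proof}
Let $g=y\nabla w$, $dm=e^wy^{-\be-1}dz$, and $a=p-1-\be$. The integral of $\partial_y(e^wy^{-\be}\phi^p)$ vanishes, so
\[
\int(\be-g_n)\phi^p\,dm=p\int\phi^{p-1}y\phi_y\,dm .
\]
Testing \eqref{1.1} with $e^wy^{a}\phi^p$ gives
\[
\int\left(|g|^p+a|g|^{p-2}g_n\right)\phi^p\,dm=-p\int\phi^{p-1}|g|^{p-2}\langle g,y\nabla\phi\rangle\,dm .
\]
Add $\kappa$ times the second identity to the first. By \eqref{3.1},
\[
\int(1+|g|^p)\phi^p\,dm\le C\int(1+|g|^{p-1})\phi^{p-1}|y\nabla\phi|\,dm ,
\]
and H\"older's inequality gives \eqref{3.3}.
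\end{proof}

The next lemma follows by raising the weight step by step, as in Agmon's method \cite{Ag}.

\begin{lemma}\label{lem3.3}
Let $1<p<\infty$ and $\be_0>\be(p)$. No $p$-harmonic function $w$ in $\R^n_+$ satisfies $\int_{|x|<1}e^{w(x,y)}dx\le Cy^{\be_0}$ for $0<y<1$.
\end{lemma}

\begin{proof}
Suppose $w$ does, and let $I(\be,R)=\int_{\R^n_+\cap B(0,R)}e^wy^{-\be-1}dz$. Then $I(\be,1)<\infty$ for $\be<\be_0$.

Assume $I(\be,R)<\infty$, where $\be>\be(p)$ and $R\le1$. Let $\chi$ be a cutoff supported in $B(0,R)$ and equal to $1$ on $B(0,R/2)$. Let $\psi$ be a cutoff equal to $0$ on $(0,1)$ and to $1$ on $(2,\infty)$. Use \eqref{3.3} with $\phi=\chi\,(y+t)^{-\de}\psi(y/\ep)$, where $0<\de\le1$. In $B(0,R)$,
\[
|y\nabla\phi|\le\de\phi+C(R)+Ct^{-\de}\mathbf 1_{\{y<2\ep\}} .
\]
If $C(p,\be)(3\de)^p\le1/2$, the first term can be absorbed on the left. Letting $\ep\to0$ and then $t\to0$, we get $I(\be+p\de,R/2)<\infty$.

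The step $\de$ is bounded below while $\be$ stays in a compact subset of $(\be(p),\infty)$. So after finitely many steps $I(n,R)<\infty$ for some $R>0$. By Lemma \ref{lem2.1}$(d)$, $e^w\le Cy$ near the origin. This contradicts Lemma \ref{lem2.4} for $-w$.
\end{proof}

\subsection{A nonexistence lemma in the half-space}

Let $s>0$. We call $\ell:\R^n_+\to\R$ \emph{$s$-admissible} if
\begin{equation}\label{3.4}
\sum_{x\in S}e^{\ell(x,y)}\le e^{10n}y^{-s}
\end{equation}
whenever $0<y\le4$ and $S\subset\{|x|\le3\}$ is $y$-separated, meaning that distinct points of $S$ are at least $y$ apart.

\begin{lemma}\label{lem3.4}
There is an absolute $c_0\in(0,1/4]$ with the following property. Let $1<p\le\infty$ and
\begin{equation}\label{3.5}
0<s<\max\{n-1-\be(p),\,c_0n\}.
\end{equation}
If $\ell$ is $s$-admissible and $0\le\theta\le1$, there is no $p$-harmonic $w$ in $\R^n_+$ with
\begin{equation}\label{3.6}
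w(e_n)=0\quad\text{and}\quad w\le\theta\ell+(1-\theta)\log y .
\end{equation}
\end{lemma}

\begin{proof}
Suppose $w$ exists. Lemma \ref{lem2.4} for $-w$ shows that $\theta>0$. Averaging \eqref{3.4} over translates of $y\Z^{n-1}$, we get for $y<1$ that
\[
\int_{|x|<1}e^{w/\theta}dx\le\int_{|x|<1}e^{\ell}dx\le e^{10n}y^{n-1-s}.
\]
If $s<n-1-\be(p)$, this contradicts Lemma \ref{lem3.3}. Since $\be(p)\le(p-1)/2$, we have $n-1-\be(p)\ge n/4$ when $p\le n$. So only the case $p>n$, $s<c_0n$ remains.

With $\omega$ as in Lemma \ref{lem2.3}, define absolute constants
\[
T=24/\omega(1)^2,\qquad A=e^{22+2T},\qquad\rho=1/(4A),
\]
and an integer $k\geq 1$ with $(1-\omega(\rho))^k\le1/2$. Put $b_j=5^{-j}$ and $r_j=\de(1+1/\rho)^j$, where $\de\le e^{-T}$ is an absolute constant so small that $r_k\le b_k$. Let $c_0=1/\log(1/\de)$.

For $\de\le y\le4$ the right side of \eqref{3.4} is at most $e^{11n}$. So by \eqref{3.6},
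\[
U(x,y)=11-\frac{w(x,y+\de)}{\theta n+1-\theta}
\]
is nonnegative for $|x|\le3$, $0\le y\le3$. Also $U(x,0)\ge T$ if $\ell(x,\de)\le-Tn$. Let $S$ be a maximal $\de$-separated subset of $\{|x|\le3:\ \ell(x,\de)>-Tn\}$. Then $S$ has at most $e^{(11+T)n}\le A^{n-1}$ points, and
\begin{equation}\label{3.7}
U(x,0)\ge T\quad\text{if }|x|\le3\text{ and }\operatorname{dist}(x,S)\ge\de .
\end{equation}

For $0\le j\le k$ let $R_j=\{|x|\le1+b_j,\ r_j\le y\le b_j\}$ and $m_j=\min\{T\omega(1),\inf_{R_j}U\}$. Take $j<k$ and $(x,y)\in R_{j+1}$, and put $h=y-r_j$. Then $\de\le r_j\le\rho h$. Since $3\rho A<1$, a comparison of volumes gives $x_1$ with $|x_1-x|\le h$ and $\operatorname{dist}(x_1,S)\ge3\rho h$. By \eqref{3.7}, $U(\cdot,0)\ge T$ within distance $2\rho h$ of $x_1$. Lemma \ref{lem2.3}, used at scale $r_j$, gives $U(\cdot,r_j)\ge T\omega(1)$ within distance $\rho h$ of $x_1$.

The cylinder $\{|x'-x_1|\le3h,\ r_j\le y'\le r_j+3h\}$ lies in $R_j$. Applying Lemma \ref{lem2.3} there to $U-m_j$, we get $U(x,y)\ge m_j+\omega(\rho)(T\omega(1)-m_j)$. Thus
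\[
T\omega(1)-m_{j+1}\le(1-\omega(\rho))(T\omega(1)-m_j).
\]
Hence $U(x,b_k)\ge T\omega(1)/2$ for $|x|\le1$. One more use of Lemma \ref{lem2.3} gives $11=U(0,1-\de)\ge T\omega(1)^2/2=12$, a contradiction.
\end{proof}

\subsection{A minimum principle}

In the rest of this section $\Om$ is a bounded $C^1$ domain, and constants may depend on $\Om$ and $p$. For $z,\ze\in\Om$ put
\[
D(z,\ze)=|z-\ze|+d(z)+d(\ze),\qquad J(z,\ze)=\frac{D(z,\ze)^2}{d(z)d(\ze)} .
\]
The function $D$ is $2$-Lipschitz in each variable, and $J\ge D/\min\{d(z),d(\ze)\}$. Also $J(z,\ze')\le J(z,\ze)J(\ze,\ze')$, because
\[
D(z,\ze')\le D(z,\ze)+D(\ze,\ze')-d(\ze)\le D(z,\ze)D(\ze,\ze')/d(\ze).
\]

\begin{lemma}\label{lem3.5}
There are $\ga,C\ge1$ with the following property. If $v$ is $p$-harmonic in $\Om$, $v(z)=0$, and $v\ge-J(z,\cdot)^\ga$ in $\Om$, then $|v|+d|\nabla v|\le CJ(z,\cdot)^\ga$ in $\Om$.
\end{lemma}

\begin{proof}
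We first claim that there is $C_0$ such that, whenever $J(z,\ze)>C_0$, some $\ze'\in\Om$ satisfies
\[
J(\ze,\ze')\le C_0\quad\text{and}\quad J(z,\ze')\le J(z,\ze)/2 .
\]
Write $D=D(z,\ze)$ and let $\eta>0$ be small. If $d(\ze)\le\eta D$, take $\ze'$ with $d(\ze')\ge4d(\ze)$ and $|\ze'-\ze|\le Cd(\ze)$. Then $D(z,\ze')\le\sqrt2D$, and the claim follows. If $d(\ze)>\eta D$ and $C_0\ge\eta^{-2}$, then $d(z)\le\eta D$. Take $\ze'$ with $|\ze'-z|\le\eta D$ and $d(\ze')\ge\eta D/C$. Then $J(z,\ze')\le C\eta D/d(z)\le J(z,\ze)/2$, and $J(\ze,\ze')\le C(\eta)$. This proves the claim.

Points with $J(\ze,\ze')\le C_0$ are joined by a Harnack chain of bounded length inside a set $\{J(\ze,\cdot)\le C_1\}$. On this set $v\ge-(C_1J(z,\ze))^\ga$. Therefore
\[
v(\ze)\le C_2\,v(\ze')+C_2(C_1J(z,\ze))^\ga ,
\]
where $C_1,C_2\geq 1$ do not depend on $\ga$. Fix $\ga$ with $2^\ga\ge2C_2$. Taking $\ze'=z$ when $J(z,\ze)\le C_0$, and using the claim and induction otherwise, we get $v(\ze)\le2C_2(C_1J(z,\ze))^\ga$. The gradient bound follows from Lemma \ref{lem2.1}$(b)$.
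\end{proof}

Put $m=\ga+n$, and note that
\begin{equation}\label{3.8}
\int_\Om D(z,\ze)^{-m}\,d\ze\le C\,d(z)^{-\ga}.
\end{equation}
Fix a positive $p$-harmonic function $u$, a number $s$ satisfying \eqref{3.5}, a finite positive measure $\nu\neq0$ on $\partial\Om$, a point $\xi_0\in\partial\Om$, and numbers $r,M>0$. Let
\[
V(z)=d(z)^{2n-s}\int|z-\xi|^{-2n}\,d\nu(\xi).
\]
Since $|z-\xi|/|z'-\xi|\le J(z,z')$ for $\xi\in\partial\Om$, we have
\begin{equation}\label{3.9}
V(z')\le J(z,z')^{4n}\,V(z).
\end{equation}
Given $\ep,\eta>0$ and $0<\de<\de_0$, define
\begin{gather*}
h=\eta V^\ep,\qquad P(z)=M|z-\xi_0|/r+2Md(z)^\ep,\qquad\varrho=(d|\nabla u|+h)\mathbf 1_{\{\de<d<\de_0\}},\\
K(z,\ze)=\Big(\frac{d(\ze)}{D(z,\ze)}\Big)^m\Big[1+\Big(\frac{d(z)}{D(z,\ze)}\Big)^\ep\Big],\qquad d\mu=\varrho(\ze)\,d(\ze)^{-n}d\ze,\\
A(z)=\ep^{8\ga+2}\int K(z,\ze)\,d\mu(\ze),\qquad\Psi=u+h+P+A .
\end{gather*}
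On the boundary, $A$ measures the variation of $u$. The bracket in $K$ is there so that distant parts of $\mu$ contribute only a positive multiple of $\log y$ to a blow-up of $A$.

\begin{lemma}\label{lem3.6}
There is $\ep\in(0,\frac1{4n})$ such that, for all $\eta,\de,\de_0$, the function $\Psi$ has no global minimum point $z\in\Om$ with $\Psi(z)\le M$.
\end{lemma}

\begin{proof}
Otherwise there are $\eta,\de,\de_0$ and such a point $z$ for each $\ep$ in a sequence tending to $0$. Constants below do not depend on $\ep,\eta,\de,\de_0,z$. All four terms of $\Psi$ are nonnegative, so $d(z)\le2^{-1/\ep}$. Write
\[
t=d(\ze),\qquad D=D(z,\ze),\qquad\si=d(z)/D,
\]
and set
\[
\La=\ep\Big[h(z)+2Md(z)^\ep+\ep^{8\ga+2}\int(t/D)^m\si^\ep\,d\mu\Big],\qquad G=\operatorname*{ess\,sup}_\Om\frac{\varrho}{J(z,\cdot)^\ga} .
\]
Here $\La>0$, and $G<\infty$ because $\varrho$ is bounded.

\emph{Step 1: $G\le C\La/\ep$.} Let $z'\in\Om$ and $J'=J(z,z')$. By \eqref{3.9} and the bound $D(z,z')\le d(z)J'$,
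\[
(h+P)(z')-(h+P)(z)\le C(\La/\ep)J' .
\]
If $D\ge4|z-z'|$, then $|D(z',\ze)/D-1|\le\min\{1/2,\,2\si J'\}$, and so
\[
K(z',\ze)-K(z,\ze)\le C(t/D)^m\si^\ep J' .
\]
If $D<4|z-z'|$, then $\varrho(\ze)\le CG\,[D(z,z')^2/(d(z)t)]^\ga$. By \eqref{3.8}, these $\ze$ contribute at most $CGJ'^\ga$ to $\int K(z',\ze)\,d\mu$. Since $\Psi(z')\ge\Psi(z)$, we conclude that
\[
u(z')-u(z)\ge-C\left(\La/\ep+\ep^{8\ga+2}G\right)J'^{\ga}\quad\text{for all }z'\in\Om .
\]
Lemma \ref{lem3.5} and \eqref{3.9} now give $G\le C(\La/\ep+\ep^{8\ga+2}G)$. For small $\ep$ the last term can be absorbed.

\emph{Step 2: blow-up.} Let $z^*$ be a boundary point nearest to $z$, and let $O$ be an orthogonal map with $z=z^*+d(z)Oe_n$. For $Z=(x,y)$ put $z'=z^*+d(z)OZ$. As $\ep\to0$ the rescaled domains converge to $\R^n_+$, and $d(z')/d(z)\to y$ locally uniformly. The estimates below are uniform for $Z$ in a compact subset of $\R^n_+$.

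Where $\si\ge\ep^4$ we have $\varrho(\ze)\le G\ep^{-8\ga}(d(z)/t)^\ga$. So by \eqref{3.8} and Step 1,
\[
\ep^{8\ga+2}\int_{\{\si\ge\ep^4\}}\big(K(z,\ze)+K(z',\ze)\big)\,d\mu\le C\ep^2G\le C\ep\La .
\]
Where $\si<\ep^4$ we have $D(z',\ze)/D=1+O(\si)$ and $\si\le\ep^2\si^\ep$. There
\begin{align*}
K(z',\ze)-K(z,\ze)&=(t/D)^m\big[\si^\ep\big((d(z')/d(z))^\ep-1\big)+O(\si)\big]\\
&=\ep\,(t/D)^m\si^\ep\,(\log y+o(1)).
\end{align*}
Since $d(z)^{1-\ep}/\ep\to0$, we also have $P(z')-P(z)=2M\ep\,d(z)^\ep(\log y+o(1))$. Finally, the functions $\ell_\ep(Z)=\log(V(z')/V(z))$ are locally uniformly bounded by \eqref{3.9}, so $h(z')-h(z)=\ep h(z)(\ell_\ep(Z)+o(1))$. With $\theta_\ep=\ep h(z)/\La\in[0,1]$, the inequality $\Psi(z')\ge\Psi(z)$ becomes
\begin{equation}\label{3.10}
w_\ep(Z):=\frac{u(z)-u(z')}{\La}\le\theta_\ep\ell_\ep(Z)+(1-\theta_\ep)\log y+o(1).
\end{equation}

We have $w_\ep(e_n)=0$. By \eqref{3.10} and Lemma \ref{lem2.1}, along a subsequence $w_\ep$ converges locally uniformly to a $p$-harmonic function $w$ in $\R^n_+$, and $\theta_\ep\to\theta$. Normalize the measures $|z-\xi|^{-2n}d\nu(\xi)$ to have mass one and transfer them to the variable $Z$. We may assume that they converge weakly in $\R^n\cup\{\infty\}$ to a probability measure $\pi$, which is carried by $\partial\R^n_+\cup\{\infty\}$. Then $\ell_\ep\to\ell$, where
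\[
e^{\ell(Z)}=y^{-s}\int\Big(\frac{y\,|e_n-\xi|}{|Z-\xi|}\Big)^{2n}d\pi(\xi)
\]
and the integrand equals $y^{2n}$ at $\xi=\infty$.

For $|x|\le3$ and $y\le4$ we have $|Z-e_n|\le6$, so the integrand is at most $7^{2n}[y^{2n}+(y/|Z-\xi|)^{2n}]$. If $S\subset\{|x|\le3\}$ is $y$-separated, counting points by volume gives
\[
\sum_{x\in S}y^{2n}\le10^{2n},\qquad\sum_{x\in S}\Big(\frac y{|Z-\xi|}\Big)^{2n}\le\sum_{j\ge0}(2^{j+2}+1)^{n-1}2^{-2nj}\le2\cdot5^n .
\]
Since $2\cdot70^{2n}\le e^{10n}$, the function $\ell$ is $s$-admissible. By \eqref{3.10}, $w$ satisfies \eqref{3.6}. This contradicts Lemma \ref{lem3.4}.
\end{proof}

\subsection{Completion of the proof}

By Lemma \ref{lem2.4} there is $\xi_0\in B\cap\partial\Om$ with $u_0=\liminf_{z\to\xi_0}u(z)<\infty$. Choose $r$ with $\bar B(\xi_0,r)\subset B$, and put $M=u_0+4$. Suppose that $\dim(\mathcal B(u)\cap B)<s$ for some $s$ satisfying \eqref{3.5}. Then there is a sequence of balls $B(\xi_j,r_j)$, $j\geq 1$, with $\xi_j\in\partial\Om$ and $\sum r_j^s<\infty$, such that each point of $\mathcal B(u)\cap B$ lies in infinitely many of them. Let $\nu$ be the sum of point masses of size $r_j^s$ at the points $\xi_j$, and take $\ep$ from Lemma \ref{lem3.6}.

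Choose $z_0$ near $\xi_0$ with $u(z_0)\le u_0+1$ and $P(z_0)\le1$. Choose $\eta$ so that $h(z_0)=1$. By Lemma \ref{lem3.5} and \eqref{3.9}, $d|\nabla u|+h\le C(u,z_0)\,d^{-\ga}$. Hence $K(z_0,\ze)\varrho(\ze)d(\ze)^{-n}$ is bounded independently of $\de,\de_0$, and we can fix $\de_0$ so small that $A(z_0)\le1$ for all $\de<\de_0$.

Now $\inf\Psi\le M$. By Lemma \ref{lem3.6} the infimum is not attained, so a minimizing sequence accumulates at some $\xi_\de\in\partial\Om$. The function $A=A_\de$ is continuous on $\bar\Om$. It follows that
\[
|\xi_\de-\xi_0|\le r\quad\text{and}\quad A_\de(\xi_\de)\le M .
\]
Let $\xi$ be a limit point of $\xi_\de$ as $\de\to0$. Since $A_\de$ increases as $\de$ decreases, $A_\de(\xi)\le M$ for every $\de$. By monotone convergence,
\begin{equation}\label{3.11}
\int_\Om\Big(\frac{d(\ze)}{|\ze-\xi|+d(\ze)}\Big)^m\big(d|\nabla u|+\eta V^\ep\big)(\ze)\,\frac{d\ze}{d(\ze)^n}<\infty .
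\end{equation}
The first term shows that $\xi\in\mathcal B(u)\cap B$. So $\xi\in B(\xi_j,r_j)$ for infinitely many $j$. For each large such $j$ there is a ball of radius $cr_j$ on which $d(\ze)$ and $|\ze-\xi|$ are comparable to $r_j$. On that ball $V\ge c$. Since $r_j\to0$, the second term in \eqref{3.11} has infinite integral. This contradiction proves Theorem \ref{thmA}. \qed

\section{Proof of Theorem \ref{thmB}}\label{sec4}

We call a locally Lipschitz function $w$ on $\R^n_+$ a \emph{profile of order} $\be>0$ if there are $C,\eta>0$, which may depend on $w$, such that the following hold.
\begin{itemize}
\item[(P1)] $y|\nabla w|\le C$, $|w(x,1)|\le C$, and $w\le C-\eta\log y$ for $y\ge1$.
\item[(P2)] At each $z$ some $\phi\in C^2$ touches $w$ from below, and the pair $g=y\nabla\phi(z)$, $X=y^2D^2\phi(z)$ satisfies $|g|+|X|\le C$ and $F(g',X)\ge\eta$ for all $g'\ne0$ with $|g'-g|\le\eta$.
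\item[(P3)] For every $R$, $\int_{|x|<R}e^{w(x,y)}dx\le C(R)\,y^\be$ when $0<y<1$.
\end{itemize}
We first show that a profile of order $\be$ produces a loss of dimension $\be$. We then construct profiles in four ranges of $p$.

\subsection{From profiles to examples}

\begin{lemma}\label{lem4.1}
Suppose there is a profile $w$ of order $\be\le n-1$ in $\R^n_+$. Then the conclusion of Theorem \ref{thmB} holds with $\dim E\le n-1-\be$.
\end{lemma}

\begin{proof}
Let $\ep>0$ be small, depending only on $n$ and $w$. Near any boundary point, after a similarity, $\Om$ coincides in $B(0,10)$ with the region above the graph of a $C^1$ function $\varphi$ with $\varphi(0)=0$ and $|\nabla\varphi|\le\ep$. Let $\varphi_y$ be the mollification of $\varphi$ at scale $y$, and put $T(x,y)=(x,y+\varphi_y(x))$ for $|x|\le2$, $0\le y\le1$. Then $T$ is a bi-Lipschitz chart for $\bar\Om$, smooth for $y>0$, with
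\[
|DT-I|+y|D^2T|\le C\ep .
\]
Finitely many of the sets $\Sigma=T(\{|x|\le1/2\}\times\{0\})$ cover $\partial\Om$.

\smallskip
\emph{Claim. Let $f\in C^\infty(\R^n)$ with $|f|\le1$, let $s>n-1-\be$ and $0<\tau<1$, and let $\mathcal K\subset\Om$ be compact. There is $f_1\in C^\infty(\R^n)$ with $|f_1|\le1$ such that $|\hat f_1-\hat f|\le4\tau$ on $\mathcal K$, and $f_1=1$ on $\Sigma$ outside finitely many balls whose radii satisfy $\sum r_i^s<\tau$.}
\smallskip

We shall take $f_1=f+\chi(1-f)$, where $0\le\chi\le1$ is smooth and vanishes on $\partial\Om\setminus T(\{|x|<3/4\}\times\{0\})$. Write $U=\hat f_1\circ T$ and $f_*=f\circ T$. On $\partial\Om$ we have $f\le f_1\le f+2\chi_0$ for a fixed continuous $\chi_0$ that vanishes on $T(\{|x|=1\}\times\{0\})$. By comparison and continuity up to the boundary, all small $r_1>0$ have the following properties, whatever $\chi$ is:
\begin{equation}\label{4.1}
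U\le f_*+\tau\ \text{ on }\{|x|=1,\ y\le r_1\},\qquad|\hat f\circ T-f_*|\le\tau\ \text{ on }\{|x|\le1,\ y\le r_1\}.
\end{equation}
We also take $r_1$ so small that the image of the last set misses $\mathcal K$.

For $0<r<r_1$ let $h(z)=\tau\exp(-\ep w(z/r))$. By (P1) and the smallness of $\ep$,
\[
h\ge\tfrac12\tau\sqrt y\ \text{ for }y\le1,\qquad h(x,r)\le2\tau .
\]
Also by (P1), we can fix $r$ so small that $h(x,r_1)\ge2$.

For $\de<r$ let $S$ be a maximal $\de$-separated subset of $\mathcal G=\{|x|\le1:\ h(x,\de)<2\}$. By (P1), $w(z/r)$ is bounded below, independently of $\de$, on the disjoint discs $B(x,\de/2)\times\{\de\}$, $x\in S$. By (P3), $S$ therefore has $O(\de^{\be-n+1})$ points. Choose $\chi$ so that $\chi(T(x,0))=0$ if $\operatorname{dist}(x,S)\le R\de$, and $\chi(T(x,0))=1$ if $|x|\le1/2$ and $\operatorname{dist}(x,S)\ge2R\de$. By \eqref{2.1}, for $x\in\mathcal G$,
\[
U(x,\de)-f_*(x,\de)\le C(f)R\de+CR^{-\alpha}\le\tau
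\]
if we take first $R$ large and then $\de$ small. For small $\de$ the required covering also holds, since $\de^{\be-n+1}(R\de)^s\to0$.

We now have $U-f_*-h\le\tau$ on the whole boundary of the cylinder $\{|x|\le1,\ \de\le y\le r_1\}$. Suppose $U-f_*-h$ has a maximum at an interior point $z$. Let $\phi$ touch $w(\cdot/r)$ from below at $z$ as in (P2), a condition that is invariant under dilation. Up to an additive constant, $\psi=-f-\tau e^{-\ep\phi\circ T^{-1}}$ touches $-\hat f_1$ from below at $T(z)$. By the chain rule, the pair $(y\nabla\psi,\,y^2D^2\psi)/(\ep h(z))$ differs from $(g,X)$ by at most
\[
C\ep+C(f)\,\frac{y}{\ep h(z)}\le C\ep+\frac{2C(f)\sqrt{r_1}}{\ep\tau},
\]
where $C$ depends only on $n$ and $w$. If $\ep$ and then $r_1$ were chosen small enough, (P2) contradicts Lemma \ref{lem2.2}.

Thus $U\le f_*+3\tau$ on $\{|x|\le1,\ y=r\}$. By \eqref{4.1}, $0\le\hat f_1-\hat f\le4\tau$ on the boundary of $\Om\setminus T(\{|x|\le1,\ y\le r\})$, and hence on $\mathcal K$. This proves the claim. By symmetry it also holds with $f_1=-1$ in place of $f_1=1$.

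Let $(\Sigma_j,\si_j)$, $j\geq 1$, be a sequence in which each of our finitely many sets $\Sigma$ is paired infinitely often with each sign $\si=\pm1$. Start with $f_0=0$ and $t_0=1$. Given $f_{j-1}$ and $t_{j-1}$, use the claim to get $f_j$ with $|\hat f_j-\hat f_{j-1}|\le2^{-j}$ on $\{d\ge t_{j-1}\}$ and $f_j=\si_j$ on $\Sigma_j\setminus E_j$. Here $E_j$ is a finite union of balls with $\sum r_i^{\,n-1-\be+1/j}<2^{-j}$. Then choose $0<t_j<t_{j-1}/2$ so that
\[
|\hat f_j(z)-f_j(\xi)|\le2^{-j}\quad\text{for }\xi\in\partial\Om,\ z\in\Om,\ |z-\xi|\le jt_j .
\]
The functions $\hat f_j$ converge locally uniformly to a $p$-harmonic $u$ with $|u|\le1$, and $|u-\hat f_j|\le2^{-j}$ on $\{d\ge t_j\}$. The set $E=\partial\Om\cap\limsup E_j$ has dimension at most $n-1-\be$. For all large $j$, a nontangential curve ending at $\xi\notin E$ contains a point $z$ with $d(z)=t_j$ and $|z-\xi|\le jt_j$. If also $\xi\in\Sigma_j$, then $|u(z)-\si_j|\le2^{1-j}$. So $u$ has both $1$ and $-1$ as cluster values along the curve.
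\end{proof}

\subsection{A lemma on gap series}

Let $1\le k\le n-1$ with $k+1\le\max\{2,p\}$. In dimension $k+1$ we then have
\begin{equation}\label{4.2}
|F(g,X)|\le3|X|,\qquad|F(g,X)-F(g',X)|\le4|X|\,|g-g'|/|g| .
\end{equation}
Let $M\ge2$ be an integer and $b>0$. A function $\Phi$ on $\overline{\R^{k+1}_+}$ is an \emph{$(M,b)$-block} if the following hold.
\begin{itemize}
\item[(B1)] $\Phi$ is $M$-Lipschitz, vanishes for $y\ge M$, and is periodic in $x$ with respect to the lattice $k^{-1/2}\Z^k$, whose cells have diameter one.
\item[(B2)] Call $z\in\R^{k+1}_+$ \emph{idle} if $y\ge1/M$ and the function $0$ touches $\Phi$ from below at $z$. At every other point of $\R^{k+1}_+$ some $\phi\in C^2$ touches $\Phi$ from below, with $1/M\le|\nabla\phi|\le M$, $|D^2\phi|\le M$, and $F[\phi]\ge1/M$ at that point.
\item[(B3)] $\mean e^{\la\Phi(\cdot,0)}\le e^{-b}$ for some $0<\la\le Mb$, the mean being taken over a cell.
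\end{itemize}

\begin{lemma}\label{lem4.2}
If there is an $(M,b)$-block, then there is a profile in $\R^n_+$ of order $cb/\log M$, with $c>0$ absolute.
\end{lemma}

\begin{proof}
Let $N=100M^4$, $\eta_0=1/(MN^3)$, and
\[
W(z)=\sum_{j\ge0}\Phi(N^jz)-\eta_0\log y,\qquad z\in\R^{k+1}_+ .
\]
Let $w=\la W$, extended to $\R^n_+$ so as to be independent of the other horizontal variables. Property (P1) follows from (B1).

For (P2) it is enough to find pairs $(g,X)$ for $W$ that are bounded, with $|g|$ and $F(g,X)$ bounded below by a positive constant. Indeed, the extra variables do not change $F(g,X)$, and $F$ is continuous where $g\ne0$. If all the points $N^jz$ are idle, then $-\eta_0\log y$ touches $W$ from below, with $|g|=\eta_0$ and $F(g,X)=\eta_0(1-1/p)$.

Otherwise let $j$ be the largest index for which $N^jz$ is not idle. Then $1/(NM)\le N^jy\le M$. Touch each term of the series from below as in (B2), and differentiate in the variable $N^jz$. The terms of index greater than $j$ contribute nothing. Those of index less than $j$, together with the logarithm, contribute a gradient and a Hessian of norm at most $3M/N$. By \eqref{4.2} the sum has gradient at least $1/(2M)$ in norm, and its value of $F$ is at least
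\[
1/M-12M^3/N-9M/N\ge1/(2M).
\]
This proves (P2).

If $N^{-m-1}<y\le N^{-m}$, then by (B1),
\[
W(x,y)=\sum_{j<m}\Phi(N^jx,0)-\eta_0\log y+O(1).
\]
Let $x$ be uniformly distributed in a cell, and expand $\sqrt k\,x$ in base $N$. Its vector digits are independent. There is a function $\Phi_j$ of the $(j+1)$st digit with $0\le\Phi_j-\Phi(N^jx,0)\le M/N$. Hence
\[
\mean\exp\Big(\la\sum_{j<m}\Phi(N^jx,0)\Big)\le e^{m(\la M/N-b)}\le e^{-3bm/4}.
\]
Since $\la\eta_0\le b/N^3\le b/(4\log N)$, (P3) holds with $\be=b/(2\log N)$.
\end{proof}

\subsection{Construction of profiles for large $p$}

Functions of the form $y^A|z|^{-B}$ were used as barriers in \cite{LMTW,ALV2}, and periodically repeated bumps in \cite[section 3]{ALV1}. We need estimates for them that are free of the dimension.

\begin{lemma}\label{lem4.3}
If $1\le k\le n-1$ and $16k\le p\le\infty$, there is a profile in $\R^n_+$ of order $ck$, with $c>0$ absolute.
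\end{lemma}

\begin{proof}
In $\R^{k+1}_+$ let $G=y^A|z|^{-A-\alpha}$ and $\theta=|x|^2/y^2$. Differentiating $\log G$, we find at $|z|=1$ that
\begin{align*}
|\nabla G|^2/G^2&=A^2\theta+\alpha^2,\\
\Delta G/G&=A(A-1)\theta+\alpha^2-A-(A+\alpha)(k-1),\\
\langle D^2G\,\nabla G,\nabla G\rangle/G^3&=A^3(A-1)\theta^2+A^2(2\alpha^2+\alpha-A)\theta+\alpha^3(\alpha+1).
\end{align*}
Take $A=3/2$ and $\alpha=3/4$. The second line is at least $-9k/4$, and the third is at least $3/8$ times the first. So for $p\ge16k$,
\[
F[G]\ge\tfrac3{16}\,G/|z|^2,\qquad|\nabla G|\ge\tfrac34\,G/|z| .
\]

Let $a=10^{-12}$, $Y=y+a$, and $Q(z)=\max G(x-j,Y)$, the maximum being over $j\in k^{-1/2}\Z^k$. It is attained at a nearest $j$, where $|x-j|\le1/2$. Thus $Q>1/2$ when $Y=1$, while $Q<1/2$ when $Y\ge3$. Put
\[
\Phi=Q-\tfrac12\ \text{ for }Y\le1,\qquad\Phi=\max\{Q-\tfrac12,0\}\ \text{ for }Y\ge1 .
\]
At each point that is not idle we have $Y\leq 3$, and $G(x-j,Y)-\frac12$ touches $\Phi$ from below for a nearest $j$. So (B1) and (B2) hold with an absolute $M$.

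On $y=0$ we have $Q\le a^{-3/4}$, and $Q>t$ only within distance $r_t=a^{2/3}t^{-4/9}$ of the lattice. The unit ball of $\R^k$ has volume at most $(2\pi e/k)^{k/2}$. So $\{Q>t\}$ fills at most a fraction $(5r_t)^k$ of a cell. Let $\la=ka^{3/4}$. For $1/4\le t\le a^{-3/4}$ we have $e^{\la t}(5r_t)^k\le(14r_t)^k\le14r_t$. Therefore
\[
\mean e^{\la Q(\cdot,0)}\le e^{\la/4}+14\la\int_0^{a^{-3/4}}r_t\,dt\le e^{\la/4}+26\la a^{1/4}\le e^{\la/3}.
\]
Thus (B3) holds with $b=\la/6$, and Lemma \ref{lem4.2} applies.
\end{proof}

\subsection{Construction of profiles for $p$ near $1$}

\begin{lemma}\label{lem4.4}
If $1<p\le9/8$, there is a profile in $\R^n_+$ of order $c(p-1)$, with $c>0$ absolute.
\end{lemma}

\begin{proof}
We construct a block with $k=1$. Let
\[
\mu=\frac1{4(p-1)}\ge2,\qquad K=200\mu,\qquad a=\frac1{100},\qquad r=400^{-402}.
\]
This $K$ is allowed in \eqref{2.2} in the plane. Put $Y=y+a$, $z_*=(1/2,-r)$, and
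\[
Q=\max_{j\in\Z}q(x-j,Y),\qquad P=\tfrac r2\,a^K(Q^K-2^{-K}),\qquad\Gamma=-\Big(\frac{2r}{|z-z_*|}\Big)^\mu .
\]
We have
\[
F[\Gamma]=\frac{1-(p-1)(\mu+1)}{p}\,\frac{|\nabla\Gamma|}{|z-z_*|}\ge\frac{|\nabla\Gamma|}{2|z-z_*|}.
\]
For $0\le x\le1$ and $y\ge0$ define
\[
\Phi=\begin{cases}\Gamma&\text{if }|z-z_*|\le a,\\ \max\{\Gamma,P\}&\text{if }|z-z_*|\ge a\text{ and }Y\le1,\\ \max\{P,0\}&\text{if }Y\ge1,\end{cases}
\]
and extend $\Phi$ periodically.

We check that the pieces fit. On $|z-z_*|=a$ we have $Q\le1/4$. Since $r^{\mu-1}\le r^{\mu/2}=400^{-201\mu}$, it follows that there
\[
P\le-\tfrac r4\,200^{-200\mu}<-(200r)^\mu=\Gamma .
\]
On the line $Y=1$, and on the segments $x\in\{0,1\}$, $Y\le1$, we have $Q\ge4/5$, so $P>0>\Gamma$. Also $\Phi=0$ for $Y\ge2$. Thus $\Phi$ is locally a maximum of finitely many smooth functions, each of which is $0$, a translate of $\Gamma$, or an increasing affine function of a translate of $q^K$. The function $0$ occurs only where $Y>1$. Where the others give the value of $\Phi$, the quantities $|z-z_*|$, $|(x-j,Y)|$, and $q$ lie between positive absolute constants. By \eqref{2.2}, (B1) and (B2) hold with $\log M\le C\mu$ and $C$ absolute.

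On $y=0$ we have $\Phi\le r/2$, and $\Phi\le-1$ for $|x-1/2|\le r$. Hence
\[
\mean e^{\Phi(\cdot,0)}\le e^{r/2}(1-2r+2r/e)\le e^{-r/2}.
\]
So (B3) holds with $\la=1$ and $b=r/2$, once $M\geq 2/r$. Now apply Lemma \ref{lem4.2}.
\end{proof}

\subsection{Construction of profiles for $p$ near $2$}

Here the constant $M$ of a block would deteriorate as $p\to2$, so we perturb a harmonic gap series directly.

\begin{lemma}\label{lem4.5}
There are absolute $c,\ep_0>0$ such that, for $0<|p-2|\le\ep_0$, there is a profile in $\R^n_+$ of order $c(p-2)^2$.
\end{lemma}

\begin{proof}
Let $\ep=p-2$ and $\ze=x_1+iy$. All functions below depend only on $\ze$ and have period $2\pi$ in $x_1$. Put
\[
v_0=(\operatorname{sgn}\ep)\operatorname{Re}\big(e^{i\ze}+\tfrac14e^{2i\ze}\big).
\]
This function is harmonic, $|\nabla v_0|=e^{-y}|1+\frac12e^{i\ze}|$, and $|D^2v_0|\le4|\nabla v_0|$. Let
\[
E_0=\frac{\langle D^2v_0\nabla v_0,\nabla v_0\rangle}{|\nabla v_0|^2}=\nabla\cdot\big(\log|\nabla v_0|\,\nabla v_0\big).
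\]
Integrating by parts and expanding the logarithm in a Fourier series, we get
\begin{align*}
\int_0^\infty y\,\mean E_0\,dy&=-\int_0^\infty\mean\big(\partial_yv_0\,\log|\nabla v_0|\big)\,dy\\
&=(\operatorname{sgn}\ep)\int_0^\infty\big(\tfrac14e^{-2y}-\tfrac1{32}e^{-4y}\big)dy=\tfrac{15}{128}\operatorname{sgn}\ep .
\end{align*}
The function $E_0$ and all its derivatives are $O(e^{-y})$. By Fourier series there is a solution of $\Delta v_1=-E_0$ which is $O(e^{-y/2})$ for $y\ge0$, together with its first two derivatives. Its mean on $y=0$ equals $-\int_0^\infty y\,\mean E_0\,dy$. So $v=v_0+\ep v_1$ has mean $-\frac{15}{128}|\ep|$ on $y=0$.

Let $N$ be a large integer, suppose $|\ep|\le1/N$, and put
\[
W(z)=\sum_{j\ge0}v(N^jz)-|\ep|N^{-1/4}\log y .
\]
This function is smooth and satisfies (P1). Let $Y_j=N^jy$, $g=y\nabla W$, and $X=y^2D^2W$. Suppose $g'\ne0$ and $|g'-g|\le1/N$, and let $\nu=g'/|g'|$. With implied constants that are absolute and independent of $N$,
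\begin{equation}\label{4.3}
pF(g',X)=|\ep|N^{-1/4}+\ep\sum_{j\ge0}Y_j^2\big[\langle D^2v_0\,\nu,\nu\rangle-E_0\big](N^jz)+O(\ep^2).
\end{equation}
At most one index has $N^{-3/4}<Y_j\le N^{1/4}$. All the others contribute $O(N^{-3/4})$, both to the sum in \eqref{4.3} and to $g$. For the remaining index, if there is one, $|g'-Y_j\nabla v_0(N^jz)|\le CN^{-3/4}$. Its term in the sum is therefore at most
\[
4Y_j^2|D^2v_0|\,\frac{|g'-Y_j\nabla v_0|}{Y_j|\nabla v_0|}\le CN^{-1/2}
\]
in absolute value. Fix an absolute $N$ so large that \eqref{4.3} is at least $|\ep|N^{-1/4}/2$ and $N^{-1/4}\log N\le1/100$. Put $\ep_0=1/N$. Then $W$ satisfies (P2).

Let $f=v(\cdot,0)-\mean v(\cdot,0)$ and $S_m=\sum_{j<m}f(N^jx_1)$. For $N^{-m-1}<y\le N^{-m}$ we have
\[
W\le S_m-|\ep|m/10+C .
\]
We use the standard approximation of a gap series by a martingale. Let $M_m$ be the conditional expectation of $S_m$ with respect to the partition of $[0,2\pi]$ into $N^m$ equal intervals. For $j\ge m$, $f(N^jx_1)$ has mean zero on each of these intervals, so $(M_m)$ is a martingale. Also $|S_m-M_m|\le C$, so its increments are bounded. The Azuma--Hoeffding inequality gives $\mean e^{\la S_m}\le Ce^{C_*\la^2m}$ for $0<\la\le1$, with $C_*\ge1$ absolute. For $\la=|\ep|/(20C_*)$ we get
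\[
\mean e^{\la W(\cdot,y)}\le C\exp\big(-\ep^2m/(400C_*)\big).
\]
Thus $w=\la W$ is a profile of order $\ep^2/(400C_*\log N)$.
\end{proof}

\subsection{Construction of profiles for the remaining $p$}

Only here do we use Theorem \ref{thm1.2}. We avoid critical points by taking maxima over small discs, a device used for the $\infty$-Laplacian by Armstrong and Smart \cite{AS}.

\begin{lemma}\label{lem4.6}
Let $I\subset(1,\infty)\setminus\{2\}$ be compact. There is $c(I)>0$ such that for all $p\in I$ and $n\geq 2$ there is a profile in $\R^n_+$ of order $c(I)$.
\end{lemma}

\begin{proof}
An $(M,b)$-block with $k=1$ for one exponent is a $(2M,b)$-block for all nearby exponents. By compactness and Lemma \ref{lem4.2}, it suffices to find one such block for each $p\in I$.

Take $\Phi_0$ from Theorem \ref{thm1.2}, with its sign chosen so that $\mean\Phi_0(\cdot,0)=-\tau<0$. Let $\Phi_L$ be the periodic $p$-harmonic function in the strip $0<y<L$ which equals $\Phi_0$ on $y=0$ and $-\tau$ on $y=L$. These functions are uniformly bounded and locally equicontinuous up to $y=0$. Let $\Phi_\infty$ be any limit of them as $L\to\infty$. We claim that $\Phi_\infty=\Phi_0$.

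Test the equations for these two functions, over one period, with $(\Phi_\infty-\Phi_0-t)_+\chi(y/R)$. Here $t>0$, and $\chi$ is a cutoff equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Both gradients are $O(1/y)$, so
\[
\int_{\{\Phi_\infty-\Phi_0>t,\ y<R\}}\big\langle|\nabla\Phi_\infty|^{p-2}\nabla\Phi_\infty-|\nabla\Phi_0|^{p-2}\nabla\Phi_0,\ \nabla\Phi_\infty-\nabla\Phi_0\big\rangle\,dz\le CR^{1-p}.
\]
Letting $R\to\infty$ shows that $(\Phi_\infty-\Phi_0-t)_+$ is constant, and hence zero. The claim follows by symmetry.

We can therefore fix $L_0\ge1$ and then $L>L_0+1$ so that $v=\Phi_L+\tau/2$ is positive on $y=L_0$. It is negative on $y=L$ and has negative mean on $y=0$. For small $r>0$ let $\psi(t)=(e^{rt}-1)/r$ and
\[
Q(z)=\max\{\psi(v(\ze)):\ |\ze-z-2re_2|\le r\},\qquad0\le y\le L-4r .
\]
As $r\to0$, $Q-v\to0$ uniformly. Fix $r$ so that $Q$ is positive on $y=L_0$, negative on $y=L-4r$, and of negative mean on $y=0$. Put $\Phi=Q$ for $y\le L_0$, $\Phi=\max\{Q,0\}$ for $L_0\le y\le L-4r$, and $\Phi=0$ above. For large $M$ this function satisfies (B1), and it satisfies (B3) with a small $\la$.

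A nonconstant $p$-harmonic function in a planar domain is not constant on any disc \cite{M}. By the strong maximum principle and Hopf's lemma, $\nabla v(\ze)\ne0$ at each point $\ze$ where the maximum defining $Q(z)$ is attained. Modulo the period, these points form a compact subset of the open strip, and $v$ is smooth near them. The function $\phi=\psi(v(\cdot+\ze-z))$ touches $Q$ from below at $z$, and there
\[
F[\phi]=(1-1/p)\,\psi''(v(\ze))\,|\nabla v(\ze)|^2>0 .
\]
By compactness, (B2) holds for large $M$.
\end{proof}

\subsection{Completion of the proof}

Recall that $\be(p)\le(p-1)/2$, and note that $\be(p)\le(p-2)^2$. For $p\ge16$ use Lemma \ref{lem4.3} with $k=\min\{n-1,\lfloor p/16\rfloor\}\ge\min\{n,p\}/32$. For $p\le9/8$ use Lemma \ref{lem4.4}, and for $0<|p-2|\le\ep_0$ use Lemma \ref{lem4.5}. For all other $p\ne2$ use Lemma \ref{lem4.6} with $I=[9/8,2-\ep_0]\cup[2+\ep_0,16]$. In each case we get a profile of order $c_1\min\{n,\be(p)\}$, with $c_1\in(0,1/2]$ absolute. Theorem \ref{thmB} follows from Lemma \ref{lem4.1}. \qed

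\section{Closing Remarks}\label{sec5}

Formula \eqref{1.3} was chosen for its simplicity. The proof of Theorem \ref{thmA} works with any smaller threshold above which \eqref{3.2} can be satisfied. For example, let $p=4$. The identity
\[
8(S^2\pm S/2-1/8)^2=8S^4\pm(8S^3-S)+1/8,
\]
with $R=aS$ and $\kappa=8/a^3$, gives \eqref{3.2} for $1/3<\be<3$. So every positive $4$-harmonic function has finite variation on a set of dimension at least $n-4/3$.

The exact value of $\tau(\Om,p)$ remains open. Since $\be(p)/(p-1)\to1/2$ both as $p\to1$ and as $p\to\infty$, a first question is whether the loss is asymptotic to $(p-1)/2$ as $p\to1$, or as $p\to\infty$ with $n$ much larger than $p$.

The flatness of the boundary at small scales entered the proof of Theorem \ref{thmA} only through the blow-up in Lemma \ref{lem3.6}. We do not know whether the bound $n-1-\be(p)$ holds in all Lipschitz domains. It would also be interesting to find the counterpart of $\be(p)$ for the $\mathcal A$-harmonic equations considered in \cite{ALV1,ALV2}.

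\begin{thebibliography}{LMTW}

\bibitem[Ag]{Ag} S. Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton University Press, 1982.

\bibitem[ALV1]{ALV1} M. Akman, J. Lewis, and A. Vogel, \emph{On a theorem of Wolff revisited}, arXiv:2002.04677.

\bibitem[ALV2]{ALV2} M. Akman, J. Lewis, and A. Vogel, \emph{Failure of Fatou type theorems for solutions to PDE of $p$-Laplace type in domains with flat boundaries}, arXiv:2109.04952.

\bibitem[AS]{AS} S. Armstrong and C. Smart, \emph{An easy proof of Jensen's theorem on the uniqueness of infinity harmonic functions}, Calc. Var. Partial Differential Equations \textbf{37} (2010).

\bibitem[ACJ]{ACJ} G. Aronsson, M. Crandall, and P. Juutinen, \emph{A tour of the theory of absolutely minimizing functions}, Bull. Amer. Math. Soc. \textbf{41} (2004).

\bibitem[B]{B} J. Bourgain, \emph{Boundedness of variation of convolution of measures}, Mat. Zametki \textbf{54} (1993).

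\bibitem[CFPR]{CFPR} A. Cant\'on, J. L. Fern\'andez, D. Pestana, and J. M. Rodr\'iguez, \emph{On harmonic functions on trees}, Potential Anal. \textbf{15} (2001).

\bibitem[FGMS]{FGMS} E. Fabes, N. Garofalo, S. Mar\'in-Malave, and S. Salsa, \emph{Fatou theorems for some nonlinear elliptic equations}, Rev. Mat. Iberoam. \textbf{4} (1988).

\bibitem[F]{F} J. Fromherz, \emph{Variational estimates for nonnegative harmonic functions}, arXiv:2607.26663.

\bibitem[FMR]{FMR} J. Fromherz, P. F. X. M\"uller, and K. Riegler, \emph{Bounding radial variation of positive harmonic functions on Lipschitz domains}, arXiv:2501.18273.

\bibitem[HKM]{HKM} J. Heinonen, T. Kilpel\"ainen, and O. Martio, \emph{Nonlinear potential theory of degenerate elliptic equations}, Dover, 2006.

\bibitem[JLM]{JLM} P. Juutinen, P. Lindqvist, and J. Manfredi, \emph{On the equivalence of viscosity solutions and weak solutions for a quasi-linear equation}, SIAM J. Math. Anal. \textbf{33} (2001).

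\bibitem[KW]{KW} R. Kaufman and J.-M. Wu, \emph{Fatou theorem of $p$-harmonic functions on trees}, Ann. Probab. \textbf{28} (2000).

\bibitem[L]{L} J. Lewis, \emph{Note on a theorem of Wolff}, in Holomorphic functions and moduli I, Math. Sci. Res. Inst. Publ. \textbf{10}, Springer, 1988.

\bibitem[LMTW]{LMTW} J. G. Llorente, J. Manfredi, W. Troy, and J.-M. Wu, \emph{On $p$-harmonic measures in half-spaces}, Ann. Mat. Pura Appl. \textbf{198} (2019).

\bibitem[LMW]{LMW} J. G. Llorente, J. Manfredi, and J.-M. Wu, \emph{$p$-Harmonic measure is not additive on null sets}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{4} (2005).

\bibitem[M]{M} J. Manfredi, \emph{$p$-harmonic functions in the plane}, Proc. Amer. Math. Soc. \textbf{103} (1988).

\bibitem[MW]{MW} J. Manfredi and A. Weitsman, \emph{On the Fatou theorem for $p$-harmonic functions}, Comm. Partial Differential Equations \textbf{13} (1988).

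\bibitem[MH]{MH} P. Mozolyako and V. Havin, \emph{Boundedness of variation of a positive harmonic function along the normals to the boundary}, Algebra i Analiz \textbf{28} (2016).

\bibitem[MR]{MR} P. F. X. M\"uller and K. Riegler, \emph{Radial variation of positive harmonic functions on Lipschitz domains}, arXiv:2003.07176.

\bibitem[T]{T} P. Tolksdorf, \emph{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations \textbf{51} (1984).

\bibitem[V]{V} H. Varpanen, \emph{On a linearized $p$-Laplace equation with rapidly oscillating coefficients}, arXiv:1506.04586.

\bibitem[W]{W} T. Wolff, \emph{Gap series constructions for the $p$-Laplacian}, J. Anal. Math. \textbf{102} (2007).

\end{thebibliography}

\end{document}
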